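\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\l}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathbb H}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\U}{\Upsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\Large\bf Traces and phases of SLE under arbitrary time changes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Loewner hulls driven by $B_{E_t}$, where $B$ is a Brownian motion and $E$ is any continuous time change independent of $B$. Their geometry is governed by the Lipschitz constant $L$ of $E$. If $L$ is finite, the hulls are generated by a curve of Hausdorff dimension $\min(2,1+L/8)$. Thus SLE with any bounded measurable parameter $\kappa(t)$ has a trace, however often $\kappa$ crosses the critical values $4$ and $8$. The proof works directly with the Loewner equation and includes SLE$_8$. The hulls form a simple curve if and only if $L\le4$. Finally, for every $p<\infty$ there is a deterministic $\kappa\in L^p$ for which almost surely there is no trace.
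\par\vspace{3mm}
\noindent\textit{key words:} Loewner evolution, time-changed Brownian motion, existence of the trace, Hausdorff dimension
\end{abstract}

\section{Introduction}

The Loewner equation turns the driving function $\sqrt\kappa B_t$, where $B$ is a standard Brownian motion, into the family of random hulls in the upper halfplane $\H$ known as SLE$_\kappa$. These hulls are generated by a curve. This was proved by Rohde and Schramm \cite{RS} for $\kappa\ne8$, and by Lawler, Schramm and Werner \cite{LSW} for $\kappa=8$. The curve is simple exactly when $\kappa\le4$ \cite{RS}, and its dimension is $\min(2,1+\kappa/8)$ \cite{Bef}. Since $\sqrt\kappa B_t$ has the law of $B_{\kappa t}$, these are statements about linear time changes. Our aim is to find out what becomes of them for a general one.

By a \emph{time change} we mean a continuous non-decreasing process $(E_t)_{t\ge0}$ with $E_0=0$ that is independent of $B$. It may be deterministic. Kobayashi, Lind and Starnes \cite{KLS} showed that $B_{E_t}$ does not generate a simple curve when $E$ is the inverse of a driftless subordinator whose Laplace exponent is regularly varying with index in $(0,1)$. For a general time change, the role of $\kappa$ is taken over by
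\[
L_T=\sup_{0\le s<t\le T}\frac{E_t-E_s}{t-s}\in[0,\infty].
\]

\begin{thm}\label{thm:trace}
Let $E$ be a time change and $T>0$. Almost surely on $\{L_T<\infty\}$, the hulls driven by $B_{E_t}$, $0\le t\le T$, are generated by a continuous curve $\g$, and
\[
\dim_H\g[0,T]=\min(2,\,1+L_T/8).
\]
\end{thm}

Equivalently, $\int_0^t\sqrt{\kappa(s)}\,dB_s$ generates a curve for every bounded measurable function $\kappa\ge0$. The question of simpleness can be answered with no assumption on $E$.

\begin{thm}\label{thm:simple}
Let $E$ be a time change and $T>0$. Almost surely, $B_{E_t}$ generates a simple curve on $[0,T]$ if and only if $L_T\le4$.
\end{thm}

The boundedness of $\kappa$ in Theorem \ref{thm:trace} cannot be relaxed to integrability of any order.

\begin{thm}\label{thm:example}
For every $p\in[1,\infty)$ there is a deterministic nonnegative $\kappa\in L^p[0,1]$ such that, with $E_t=\int_0^t\kappa(s)\,ds$, almost surely there is no $T\in(0,1]$ for which $B_{E_t}$ generates a curve on $[0,T]$.
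\end{thm}

SLE with non-constant $\kappa$ was considered by Friz and Shekhar \cite{FS}, who obtained a trace when $\sup\kappa<2$. The closest earlier work is by Margarint, Shekhar and Yuan \cite{MSY}, who asked whether Loewner chains driven by semimartingales are generated by curves, and when these curves are simple. Allowing $\kappa$ to be adapted, they obtained a trace when $\kappa$ stays in a compact subinterval of $[0,8)$ or of $(8,\infty)$, and a simple trace when $\kappa\le4$. So the ``if'' half of Theorem \ref{thm:simple} is theirs. Theorem \ref{thm:example} answers their first question in the negative, even for Gaussian martingales. We do not give a criterion for the existence of a trace when $L_T=\infty$.

The existence proofs in \cite{RS,FS,MSY} rest on a power bound for the derivative of the inverse Loewner map at the tip, uniformly in time. That bound fails for $\kappa=8$, and the proofs for this value use the uniform spanning tree \cite{LSW} or the Gaussian free field \cite{AM,KMS}. Neither tool is available when $\kappa$ varies. We prove the derivative bound only at times that remain visible on the boundary of a later hull. This gives local connectivity at each fixed time, and it shows that a small boundary disc is swallowed almost as soon as it is touched. We then show that a discontinuity of the tip is very unlikely to cross a given thick annulus. The first macroscopic discontinuity would be a predictable time, and just before it a summable family of annuli would have to be crossed. Independence of $E$ and $B$ is used throughout, most notably in Lemma \ref{lem:stretch}.

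The paper is organized as follows. Section \ref{sec:back} fixes notation. Section \ref{sec:point} follows a single point under the flow, and Section \ref{sec:fixed} describes the hull at a fixed time. The three theorems are proved in Section \ref{sec:main}, where we also return to inverse subordinators.

\section{Background}\label{sec:back}

\subsection{Loewner Equation}

Let $\l$ be continuous with $\l_0=0$, and let $g_t(z)$ solve
\[
\partial_tg_t(z)=\frac2{g_t(z)-\l_t},\qquad g_0(z)=z,
\]
up to the time $T_z$ at which $z$ is \emph{swallowed}, with $T_0=0$. The hull is $K_t=\{z\in\overline\H:T_z\le t\}$, and $H_t=\H\setminus K_t$. A continuous curve $\g$ \emph{generates} the hulls if each $H_t$ is the unbounded component of $\H\setminus\g[0,t]$. As in \cite{KLS}, a simple generating curve is also required to lie in $\H$ for $t>0$.

Put $f_t(w)=g_t^{-1}(w+\l_t)$, and call $\{f_t(iy):y>0\}$ the \emph{ray} at time $t$. The chain \emph{restarted} at $s$ is driven by $\l_{s+\cdot}-\l_s$. Its maps $f_{s,t}$ satisfy $f_t=f_s\circ f_{s,t}$. The \emph{backward flow} $\zeta_v=f_{t-v,t}(w)$ solves
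\begin{equation}\label{eq:back}
d\zeta_v=-\frac{2\,dv}{\zeta_v}+d(\l_t-\l_{t-v}),\qquad \zeta_0=w .
\end{equation}
We use the following standard facts \cite{Law,RS}. Both $K_t$ and $f_t(iy)$ lie above the interval $\l[0,t]$. The height of $K_t$ is at most $2\sqrt t$, and $y\le\Im f_t(iy)\le\sqrt{y^2+4t}$. Also
\begin{equation}\label{eq:move}
|f_t(w)-w|\le C\bigl(\sqrt t+\sup\nolimits_{[0,t]}|\l|\bigr).
\end{equation}
For $t>0$, $K_t$ is the closure of $K_t\cap\H$. If $f_t(iy)$ converges locally uniformly in $t$ as $y\downarrow0$, the limit generates the hulls. ``Koebe'' refers to the distortion and one-quarter theorems \cite{Pom}.

Write $Z_t=X_t+iY_t=g_t(z)-\l_t$. For $z\in\H$ let $S_t=Y_t/|Z_t|$ and $\U_t=Y_t/|g_t'(z)|$. Then $\U_t\asymp\dist(z,\partial H_t)$, and
\begin{equation}\label{eq:logs}
d\log Y_t=-\frac{2\,dt}{|Z_t|^2},\qquad d\log\U_t=-\frac{4S_t^2\,dt}{|Z_t|^2}.
\end{equation}
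For real $x>0$ let $J_t=g_t'(x)/X_t$ and $\Delta_t=\dist(x,K_t)$. By reflection and Koebe,
\begin{equation}\label{eq:JD}
J_t\le4/\Delta_t .
\end{equation}

\subsection{Random Time Changes}

By conditioning, we may take $E$ to be deterministic. Then $\l_t=B_{E_t}$ is a martingale with independent increments and quadratic variation $E$. The \emph{speed} of an interval $[s,t]$ is $(E_t-E_s)/(t-s)$.

Until the end of Section \ref{sec:exist}, except in Lemma \ref{lem:hit}, we fix $L\ge8$ and assume that $E$ is $L$-Lipschitz on $[0,\infty)$. We write $\l=\int\sqrt{E'}\,dW$ and use the augmented filtration $(\F_t)$ of the Brownian motion $W$. Positive constants $c,C$ depend only on $L$ unless we say otherwise. Our class of drivers is preserved by Brownian scaling, by reflection, by time reversal, and by restarting at a stopping time (conditionally on the past). So every estimate may be applied after these operations.

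\begin{lemma}\label{lem:bubble}
Let $z\in\H$. Almost surely, if $T_z<\infty$ and $\inf_{t<T_z}\U_t>0$, then $S_t\to0$ as $t\uparrow T_z$.
\end{lemma}

\begin{proof}
It\^o's formula gives
\[
d\log S=\frac{X}{|Z|^2}\,d\l+\frac{(X^2-Y^2)\,dE-8X^2\,dt}{2|Z|^4}.
\]
So the drift and quadratic variation of $S^2$ are bounded by $CS^2dt/|Z|^2$, which has finite integral by \eqref{eq:logs}. Hence $S$ converges. Since $Y\to0$, we have $\int dt/|Z|^2=\infty$, and the limit must be $0$.
\end{proof}

\section{Flow of a Single Point}\label{sec:point}

\subsection{Swallowing of Real Points}

The first lemma says that only the average speed matters for hitting the real line. Its proof is modeled on the martingale method for random coverings \cite{Kah}.

\begin{lemma}\label{lem:hit}
Let $E$ be any deterministic time change with $E_h\ge(4+\e)h>0$, where $\e>0$. Then $\P(T_x\le h)\ge c\exp(-Cx^2/E_h)$ for $x>0$, with $c,C$ depending only on $\e$.
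\end{lemma}

\begin{proof}
Scale so that $E_h=1$. Let $d\mu=4\,dt+dE$ on $[0,h]$, and let $\nu$ be the image of $\mu$ under $E$. Its mass is at most $2a'$, where $a'=\frac12+\frac2{4+\e}<1$. Fix $a\in(a',1)$ and let
\[
F=\{s\in(0,1]:\nu[v,s]\le2a(s-v)\text{ for all }0\le v<s\}.
\]
The rising sun lemma gives $|F|\ge1-a'/a$. The process $U=X^2$ satisfies $dU=d\mu-2X\,d\l$. Hence
\[
M^s_t=\exp\Bigl(-\frac{U_t}{2(s-E_t)}+\int_0^t\frac{d\mu_v}{2(s-E_v)}\Bigr)
\]
is a local martingale while $E_t<s$. For $s\in F$, integration by parts bounds the last integral by $a+a\log(s/(s-E_t))$.

Let $\tau$ be the first time that $U=\delta$, where $\delta<x^2$. Before $\tau$, the process $M^s$ is bounded and tends to $0$ as $E_t\uparrow s$. Optional stopping gives
\[
e^{-x^2/2s}\le e\,\E[(s-E_\tau)^{-a};E_\tau<s].
\]
Integrating over $F$ gives $\int_Fe^{-x^2/2s}ds\le\frac e{1-a}\P(\tau\le h)$. Now let $\delta\downarrow0$.
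\end{proof}

Suppose that $E$ is eventually constant. Let $p(t,u)>0$ be the probability that $\sqrt u$ is never swallowed by the chain restarted at $t$. Then $p(t,X_t^2)\mathbf 1_{t<T_x}$ is a martingale.

\begin{lemma}\label{lem:p}
The function $p(t,\cdot)$ is non-decreasing and concave on $(0,\infty)$. In particular $p(t,au)\le a\,p(t,u)$ for $a\ge1$. If $[t,t+h]$ has speed at least $5$ and $c_1\le h\le1$, then $p(t,1.1)\ge(1+c)p(t,1)$ with $c=c(L,c_1)$.
\end{lemma}

\begin{proof}
Take $t=0$. Until it vanishes, $X^2$ has the law of the solution of
\[
dU=(4+E')\,dt+2\sqrt{E'U}\,dW,\qquad U_0=u .
\]
Solutions are unique by the Yamada--Watanabe theorem. So, as for squared Bessel processes \cite[Ch.~XI]{RY}, $U$ is in law the sum of the solution $U^0$ started at $0$ and an independent solution $V$ of the driftless equation started at $u$. The process $V$ is absorbed at $0$, and $\P(V_s=0)=e^{-u/2E_s}$. If $g$ is the last zero of $U^0$, we get $p(0,u)=\E[1-e^{-u/2E_g}]$. This is non-decreasing and concave.

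For the last claim, let $M$ be a large constant. By Lemma \ref{lem:hit}, with probability at least $c$ we have $T_1\le h$ and $\sup_{[0,h]}|\l|\le M/2$. Hence $p(0,M^2)-p(0,1)\ge c\,p(h,M^2/4)$. Jensen's inequality gives $p(0,1)\le p(h,5+L)\le p(h,M^2/4)$. So $p(0,M^2)\ge(1+c)p(0,1)$, and concavity finishes the proof.
\end{proof}

\subsection{Steps}

Fix a small $\eta=\eta(L)>0$. Given a point and a stopping time $u_0$ at which it is not yet swallowed, let $u_{j+1}$ be the first $t>u_j$ with
\[
t-u_j=\eta|Z_{u_j}|^2\qquad\text{or}\qquad|\l_t-\l_{u_j}|=|Z_{u_j}|/4 .
\]
These times increase to $T_z$. During the \emph{step} $[u_j,u_{j+1}]$ we have $|Z_t-Z_{u_j}|\le|Z_{u_j}|/3$. We write $Z_j,J_j,\dots$ for values at time $u_j$, and note that $J_{j+1}\le2J_j$. Let $\kappa_j$ be the speed of the \emph{window} $W_j=[u_j,u_j+\eta|Z_j|^2]$. It is known at time $u_j$.

\begin{lemma}\label{lem:step}
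\begin{enumerate}
\item[(a)] For $x>0$, if $\kappa_j\ge5$ then $\E[J_{j+1}\mid\F_{u_j}]\ge(1+c)J_j$.
\item[(b)] For $x>0$, if $\kappa_j\le7$ then $\E[J_{j+1}^{1/20}\mid\F_{u_j}]\le(1-c)J_j^{1/20}$.
\item[(c)] Let $E$ be eventually constant. There are constants $q,A>0$ such that, for $z\in\H$, the quantity $\Phi_j=p(u_j,|Z_j|^2)^{1/2}S_j^q\U_j^A$ satisfies $\E[\Phi_{j+1}\mid\F_{u_j}]\le(1-c)\Phi_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restart and scale so that the step is $[0,\tau]$ and the point has modulus $1$. Let $\xi_t=X_t(1)$ and $J_t=J_t(1)$. By It\^o's formula,
\[
\E J_\tau^r=1+r\,\E\int_0^\tau\frac{J_t^r}{\xi_t^2}\Bigl(\frac{1+r}2dE_t-4\,dt\Bigr)
=1+r\eta\Bigl(\frac{1+r}2\kappa_j-4\Bigr)+O(\eta^{3/2}).
\]
Here we used $J_t^r\xi_t^{-2}=1+O(|\l_t|+\eta)$ and $\P(\tau<\eta)\le C\eta$. Taking $r=1$ and $r=1/20$ gives (a) and (b).

For (c), consider the martingale $M_t=p(t,\xi_t^2)/p(0,1)$, $t\le\tau$. We first show that
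\begin{equation}\label{eq:realstep}
\E[M_\tau^{1/2}J_\tau^q]\le1-c
\end{equation}
for a small constant $q$. If $\kappa_j\le7$, this follows from (b) and the Cauchy--Schwarz and Jensen inequalities. If $\kappa_j>7$, choose $v$ with $E_v=\eta$. Lemma \ref{lem:p} applies to $[v,\eta]$. The events $\{\tau>v,\ \xi_v^2\le1\}$ and $\{\tau>v,\ \xi_v^2\ge1.1\}$ each have probability at least $c$, and the values of $M_v$ on them differ by a factor of at least $1+c$. Therefore
\[
\E M_\tau^{1/2}\le\E M_{\tau\wedge v}^{1/2}=1-\tfrac12\E(M_{\tau\wedge v}^{1/2}-1)^2\le1-c .
\]
As $J_\tau\le2$, this gives \eqref{eq:realstep} for small $q$.

By symmetry let $\Re z\ge0$. If $S_0\le\e$, then $|Z_\tau|=\xi_\tau(1+O(\e))$ and $S_\tau/S_0=J_\tau(1+O(\e))$. Since $\U$ decreases, \eqref{eq:realstep} and Lemma \ref{lem:p} give (c) for a small constant $\e$ and any $A$. If $S_0>\e$, then \eqref{eq:logs} gives $\U_\tau/\U_0\le e^{-c\e^2\tau}$. So the expected ratio of the $\Phi$'s is at most $C(\E e^{-2cA\e^2\tau})^{1/2}$. Since $\P(\tau\le t)\le Ct$, this is below $1/2$ for large $A$.
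\end{proof}

\subsection{Fast and Slow Stretches}

Divide the steps of a real point into alternating \emph{stretches}. A \emph{fast} stretch begins at a step with $\kappa_j>7$ and lasts until just before the next step with $\kappa_j<5$. There a \emph{slow} stretch begins, which lasts until just before the next step with $\kappa_j>7$. The first stretch is slow if $\kappa_0\le7$.

\begin{lemma}\label{lem:stretch}
There are constants $N,c$ such that, with probability at least $c$, there are at most $N$ stretches.
\end{lemma}

The proof uses a stopping construction of Carleson type \cite{Gar} and the following density bound.

\begin{lemma}\label{lem:density}
For all $t,y>0$ we have $\int_0^\infty\P(T_x>t,\ X_t(x)\le y)\,x\,dx\le y^2/2$.
\end{lemma}

\begin{proof}
Substitute $x=f_t(w)$. The integral becomes $\int_0^y\E[\zeta_t\,\partial_w\zeta_t;\ \zeta>0\text{ on }[0,t]]\,dw$. By \eqref{eq:back}, $\zeta\,\partial_w\zeta$ is a positive local martingale started at $w$ until $\zeta$ vanishes. So the expectation is at most $w$.
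\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stretch}]
By restarting at the first fast stretch, we may assume that $u_0=0$, $x=1$ and $E_\eta>7\eta$. Choose $v$ with $E_v=\eta$, and let $G=\{\sup_{[0,v]}|\l|<1/4\}$. On $[0,v]$ write $\l_t=\beta_t+\l_vE_t/\eta$, with $\beta$ independent of $\l_v$. Given $\beta$, the event $G$ restricts $\l_v$ to an interval. On this interval, differentiating the Loewner equation gives $\partial X_v/\partial\l_v\le-1/2$. So on $G$ the variable $X_v\in[2/3,4/3]$ has a bounded density. Lemma \ref{lem:density} now gives
\begin{equation}\label{eq:dens}
\P(G,\ T_1>t,\ X_t\le y)\le Cy^2\qquad(t\ge v).
\end{equation}
By Lemma \ref{lem:hit}, the event $G'=G\cap\{T_1\le\eta,\ \sup_{t<T_1}X_t\le C\}$ has probability at least $c$. On $G'$ all windows lie in the left half of a fixed dyadic interval $I_0$.

Color $I_0$ red if its speed is at least $6$, and blue otherwise. Give each dyadic subinterval the color of its parent, except that intervals of speed below $5.5$ are blue and intervals of speed above $6.5$ are red. Dyadic speeds form a bounded martingale for Lebesgue measure. So, by Doob's upcrossing inequality, the intervals whose color differs from that of their parent have total length at most $C$.

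Call an interval \emph{critical} if its color differs from that of its parent or of an adjacent interval of the same length. If two adjacent intervals differ in color, then one of them, or an ancestor having their common endpoint as an endpoint, differs from its parent. Summing geometric series, we see that the critical intervals also have total length at most $C$.

Say that a dyadic interval is \emph{near} step $j$ if it meets $W_j$ and its length is between $|W_j|/(800L)$ and $|W_j|/(50L)$. If no interval near step $j$ is critical, they all have one color. Then $\kappa_j>5$ if the color is red, and $\kappa_j<7$ if it is blue. Some interval is near both step $j$ and step $j+1$. Hence on $G'$, between the beginnings of two consecutive stretches (inclusive), some step is near a critical interval.

Suppose that $I$ is near step $j\ge1$. With conditional probability at least $1/2$, the driver moves by less than $X_j/16$ in the next $2|W_j|$ units of time. In that case at most $C$ further steps begin by time $\sup I$, and $0<X_{\sup I}\le C|I|^{1/2}$. The first fact gives the number of steps near $I$ a geometric tail, given that there is one. The second fact and \eqref{eq:dens} show that there is one, on $G$, with probability at most $C|I|$. Summing over critical $I$ bounds the expected number of stretches on $G'$. Markov's inequality completes the proof.
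\end{proof}

As a consequence, the hull has a definite chance of not approaching $x$ much further before there is a time at which $x$ is in view of the tip and the speed exceeds $4$.

\begin{lemma}\label{lem:approach}
There is a constant $M$ with the following property. Start the steps of $x>0$ at a stopping time $u_0<T_x$, and let $\Delta=\Delta_{u_0}$. Let $k\le\infty$ be the first index at which
\[
\text{\rm(i) }\ \kappa_k\ge5\text{ and }J_k\ge1/\Delta,\qquad\text{or}\qquad\text{\rm(ii) }\ J_0+\dots+J_k>M/\Delta .
\]
Then $\Delta_t\ge c\Delta$ for $t\le u_k$ (for $t<T_x$, if $k=\infty$). With conditional probability at least $c$, either $k=\infty$ or {\rm(i)} holds at $k$.
\end{lemma}

\begin{proof}
For $|z-x|\le c\Delta$ let $D_t=(g_t(z)-g_t(x))/g_t'(x)$. Koebe gives $|D_{u_0}|\le2|z-x|$. The Loewner equation gives $|\partial_tD|\le4|D|^2J/X^2$ as long as $|D|J\le1/2$. The integral of $J/X^2$ over step $j$ is at most $CJ_j$. So if $c=c(M)$ is small, then $|D|\le4|z-x|$ and $|D|J\le1/2$ up to time $u_k$, and $z$ is not swallowed. This proves the first claim. By \eqref{eq:JD}, the same argument shows that $\Delta_t$ drops by at most a constant factor in any one step.

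Now consider only the steps before (i) first holds. In a fast stretch they have $J_j<1/\Delta$. So Lemma \ref{lem:step}(a) and optional stopping give $\E\sum J_j\le C/\Delta$ over the stretch. A slow stretch begins with $J\le4/\Delta$, so Lemma \ref{lem:step}(b) gives $\E\sum(\Delta J_j)^{1/20}\le C$ over the stretch. Thus the sum of the $J_j$ over the first $N$ stretches exceeds $M/\Delta$ with a probability that tends to $0$ uniformly as $M\to\infty$. Lemma \ref{lem:stretch} gives the second claim.
\end{proof}

\section{Hulls at a Fixed Time}\label{sec:fixed}

Fix a deterministic $T>0$. In this section, constants $C$ may also depend on an upper bound for $T$.

\subsection{Exposed Times}

Call $t\le T$ \emph{exposed} if the chain restarted at $t$ has, by time $T$, swallowed no positive real point or no negative real point. In particular $T$ is exposed. Let $\mathcal U$ be the class of univalent maps from $\H$ into the strip $\{0<\Im w<\pi\}$. By the Schwarz--Pick lemma, $\Im z\,|\phi'(z)|\le1$ for $\phi\in\mathcal U$.

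\begin{prop}\label{prop:exposed}
Let $\phi\in\mathcal U$ and $0<y_0<1/2$. With probability at least $1-Cy_0^c$,
\begin{equation}\label{eq:exposed}
\int_0^{y_0}|(\phi\circ f_t)'(iy)|\,dy\le Cy_0^c
\end{equation}
for all exposed $t\ge y_0^{1/4}$. If $|\phi'|\le2$ on $B(0,1/2)\cap\H$, the same holds for all exposed $t$. The constants do not depend on $\phi$.
\end{prop}

\begin{proof}
Make $E$ constant after $T$. Fix a small $y$, a number $\delta\in(0,1)$ and $z\in\H$. We first bound the probability that some exposed $t$ satisfies
\begin{equation}\label{eq:bad}
|Z_t-iy|\le y/2,\qquad\U_t\ge\delta\Im z,\qquad\max(t,2|z|)\ge y^{1/4}.
\end{equation}
Start the steps at the first time $u_0$ that $|Z|\ge y^{1/4}/2$. Then $u_0\le t$, since otherwise \eqref{eq:logs} would give $Y_t\le\exp(-8y^{-1/4})$. Suppose that $t$ lies in step $j$. Then $|Z_j|\asymp y$, $S_j\ge c$ and $\U_j\ge\delta\Im z$. A step lowers $\log Y$ by at most $1$, so $e^{-j}S_{u_0}\le Cy^{3/4}$.

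For the chain restarted at $u_j$, the real points $\pm|Z_j|$ survive step $j$. As $t$ is exposed, one of them is never swallowed. Given $\F_{u_j}$, this has probability at most $2p(u_j,|Z_j|^2)^{1/2}$. Lemma \ref{lem:step}(c) therefore bounds the probability of \eqref{eq:bad} by
\begin{equation}\label{eq:onepoint}
C\delta^{-A}\,\E\sum_{j:\ e^{-j}S_{u_0}\le Cy^{3/4}}(1-c)^jS_{u_0}^q\le C\delta^{-A}y^{c_1}
\end{equation}
for a constant $c_1>0$.

We pass to all times by a grid argument, as in \cite{MSY,Yuan}. Suppose that $t$ is exposed, that $z_0=f_t(iy)$ has $\max(t,|z_0|)\ge y^{1/4}$, and that $y|(\phi\circ f_t)'(iy)|\ge\delta$. Outside an event of probability $Cy$ we have $|z_0|\le1/y$. As $\Im z_0\ge y$, the point $\phi(z_0)$ then lies in the deterministic set
\[
\{\phi(z):\ \Im z\,|\phi'(z)|\ge\delta,\ |\phi(z)-\phi(i)|\le C\log(1/y)\}.
\]
This set has a $c\delta$-net with at most $C\delta^{-2}\log(1/y)$ points. By Koebe, applied to $\phi\circ f_t$, the preimage $z$ of some point of the net satisfies \eqref{eq:bad} with $c\delta$ in place of $\delta$. Take $\delta$ to be a small power of $y$. By \eqref{eq:onepoint}, the probability that such a $t$ exists is at most $Cy^c$.

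Summing over $y=2^{-n}y_0$ and using Koebe gives the first claim. For the second, note that if $|z_0|<y^{1/4}$, then $y|(\phi\circ f_t)'(iy)|\le\Im z_0\,|\phi'(z_0)|\le2y^{1/4}$.
\end{proof}

Taking $\phi(z)=\log(z+i)$, we see that almost surely $\g(t)=\lim_{y\downarrow0}f_t(iy)$ exists uniformly on the set of exposed times. So $\g$ is uniformly continuous on this set.

\subsection{Boundary of the Hull}

For real $w\ne0$, run the backward flow from $w$ at time $T$. If it vanishes at a backward time $v<T$, let $t(w)=T-v$. Otherwise let $t(w)=0$. We call $t(w)$ the \emph{birth time} of $w$. Real solutions are ordered, so $t(w)$ is monotone on each half-line and every positive birth time is exposed. If $t(w)=0$, then $f_T(w+i\e)$ tends, as $\e\downarrow0$, to the real endpoint of the backward solution. This endpoint is monotone in $w$.

\begin{prop}\label{prop:boundary}
Let $\phi\in\mathcal U$. Almost surely, for almost every $w$ with $t(w)>0$,
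\begin{equation}\label{eq:birth}
\lim_{\e\downarrow0}\phi(f_T(w+i\e))=\lim_{y\downarrow0}\phi(f_{t(w)}(iy)).
\end{equation}
Moreover, $f_T$ almost surely extends continuously to $\overline\H$.
\end{prop}

\begin{proof}
Fix $w$, let $\sigma=T-t(w)$, and work on $\{\sigma<T\}$. Let $\zeta$ be the backward flow from $w+i\e$. Continuity in the initial condition and \eqref{eq:move} give $\zeta_\sigma\to0$ as $\e\downarrow0$. Let $\sigma_\e$ be the first time after $\sigma$ at which $|\Re\zeta|\le\Im\zeta$, capped at $T$. On $[\sigma,\sigma_\e]$, the process $|\Re\zeta|$ is a positive supermartingale with drift at most $-1/|\Re\zeta|$. So its supremum and $\int dv/|\Re\zeta|$ tend to $0$ in probability. Hence $\sigma_\e\to\sigma$ and $\zeta_{\sigma_\e}\to0$ in probability.

Put $t_\e=T-\sigma_\e$, so that $f_T(w+i\e)=f_{t_\e}(\zeta_{\sigma_\e})$. Since $\sigma_\e$ is a stopping time of the reversed driver, we may condition on the backward flow up to $\sigma_\e$ and apply Proposition \ref{prop:exposed} with terminal time $t_\e$. Together with Koebe, this gives
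\[
|\phi(f_T(w+i\e))-\phi(f_{t_\e}(iy_0))|\le Cy_0^c
\]
outside an event of probability $Cy_0^c+\P(0<t(w)\le2y_0^{1/4})+o(1)$. Letting $\e\downarrow0$ and then $y_0\downarrow0$ proves \eqref{eq:birth} with the left side a limit in probability. A univalent function has vertical limits almost everywhere, so Fubini's theorem gives the first claim.

Thus the boundary values of $f_T$ agree almost everywhere with $\g(t(w))$ where $t(w)>0$, and with a monotone real function elsewhere. This function of $w$ has one-sided limits at every point. The analytic function $f_T(w)-w$ is bounded, so by Lindel\"of's theorem its boundary values cannot have a jump. It is therefore the Poisson integral of a continuous function.
\end{proof}

\begin{cor}\label{cor:seal}
The probability that $B(1,r)\cap\H$ meets both $K_T$ and $H_T$ is at most $Cr^{c_0}$, where $c_0=c_0(L)>0$.
\end{cor}

\begin{proof}
On this event, $f_T(w)\in B(1,r)\cap\H$ for all $w$ in some real interval. These $w$ have positive birth times. Let $\phi(z)=\log(z-1)$. By \eqref{eq:birth}, some exposed $t$ has $\lim_{y\downarrow0}\Re\phi(f_t(iy))<\log r$. But $\Re\phi(f_t(iy_0))\ge\log y_0$. So \eqref{eq:exposed} fails for $y_0=2r$ when $r$ is small.
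\end{proof}

\section{Curves Generated with Time Change}\label{sec:main}

\subsection{Existence of the Trace}\label{sec:exist}

Let $\CC(t)$ be the set of all limits of $f_{t_n}(iy_n)$ with $t_n\to t$ and $y_n\downarrow0$. It is a decreasing intersection of continua, hence a continuum, and it is upper semicontinuous in $t$. We must show that every $\CC(t)$ is a point, for then $f_t(iy)$ converges locally uniformly.

For $s<t$, let $\CC_s(t)$ be the same set for the chain restarted at $s$. By Proposition \ref{prop:boundary}, almost surely $\CC(t)=f_s(\CC_s(t))$ whenever $s<t$ and $s$ is rational. For real $x$, say that a set \emph{crosses} $A(x,r,R)$ if it meets both $\{|z-x|<r\}$ and $\{|z-x|>R\}$. We write $m=\log(R/r)$. In the next two lemmas we may assume that $m$ is large.

\begin{lemma}\label{lem:annulus}
If $R\le|x|$, the probability that some $\CC(t)$ crosses $A(x,r,R)$ is at most $Ce^{-c\sqrt m}$.
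\end{lemma}

\begin{proof}
Let $x>0$, $I=B(x,r)\cap\H$ and $\rho=e^{-\sqrt m}$. If $\Delta_t\ge Cr$, then Koebe and \eqref{eq:JD} give $|Z_t(z)-X_t(x)|\le X_t(x)/2$ on $I$, so the ray misses $I$. If this holds for all $t<T_x$, then $I$ is swallowed together with $x$ and there is no crossing.

We run a sequence of \emph{rounds}. The first begins at the first step time with $\Delta_t\le R/C_1$, where $C_1$ is chosen below. At that time $\Delta_t\ge cR/C_1$. Each round starts by running Lemma \ref{lem:approach}, with $\Delta$ the current distance. If $k=\infty$, the round \emph{succeeds}. If $k<\infty$ and (i) does not hold, it \emph{fails}. Otherwise we attempt the three stages below. The round succeeds if all three are completed. It fails as soon as one of their requirements is violated, and the next round begins at that moment.

\smallskip\noindent\emph{Stage 1: waiting for a fast interval.}
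Divide $W_k$ into equal parts of length $hX_k^2$, where $h$ is a small constant. Require that step $k$ last until the beginning of the first part whose speed is at least $4.5$. This has probability at least $1/2$. Restart there, and scale so that $x$ corresponds to the point $1$. Let $F$ be the map from the new coordinates to the original ones.

We have $J\ge c/\Delta$ and $\dist(x,K)\ge c\Delta$ at this time. By reflection and Koebe, $F$ is univalent on $\mathbb C\setminus(-\infty,1-\theta]$, with $F(1)=x$ and $F'(1)\asymp\Delta$. Here $\theta\in(0,\sqrt\eta)$ is a constant that does not depend on $h$, and we take $h$ small compared with $\theta^2$. Since $\kappa_k\ge5$ and the parts we skipped have speed below $4.5$, there are $h_1\in[h/2,3h]$ and $h_2\le3\eta$ such that $[0,h_1]$ and $[h_1,h_2]$ have speed at least $4.5$ and $E_{h_2}-E_{h_1}\ge\eta/8$.

\smallskip\noindent\emph{Stage 2: leaving the old boundary behind.}
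Let $o=1-\theta/2$, and choose $v$ with $E_v=E_{h_1}/20$. Require that
\[
|\l_t-oE_t/E_v|\le\sqrt h\ \text{ on }[0,v],\qquad|\l_t-o|\le C\sqrt h\ \text{ on }[v,h_1],\qquad T_o\le h_1 .
\]
The first condition has probability at least $c$ by the Cameron--Martin theorem. Under it, either $T_o\le v$ or $X_v(o)\le4\sqrt h$. The speed of $[v,h_1]$ exceeds $4.2$. So, by Lemma \ref{lem:hit}, all three conditions hold with probability at least $c$, if $C=C(L)$ is large.

Let $t_0=h/(200L)$, so that $\l<1/4$ on $[0,t_0]$. We also require \eqref{eq:exposed} for all exposed $t\ge t_0$, with $T=h_1$ and $\phi=\log(F-x)$. If the constant $y_0\le t_0^4$ is small enough, the probability remains at least $c$.

Let $G=F\circ g_{h_1}^{-1}-x$. We claim that, almost surely on this event,
\begin{equation}\label{eq:box}
|G|\le C\Delta\qquad\text{on }\mathcal R=[0.6,1.5]\times(0,1/2].
\end{equation}
Consider a real solution of the Loewner equation that lies in $[1/2,2]$ at time $h_1$. If it is to the left of the driver, it has been moving left, so it was born after $t_0$. If it is to the right, then either it was born after $t_0$ or it started in $(o,2]$ at time $0$. Indeed, any other solution on the right lies between the driver and $g_t(o)$, and is swallowed by time $T_o$.

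On $(o,2]$ we have $|F-x|\le C\Delta$ by Koebe. The same bound holds at the points $f_t(iy_0)$, which lie in a fixed compact subset of $\H$. So \eqref{eq:birth} and \eqref{eq:exposed} give $|G|\le C\Delta$ almost everywhere on $[1/2,2]$. Also $|G(i)|\le C\Delta$. Since $\arg G\in(0,\pi)$, the function $\log|G/G(i)|$ is the Poisson integral of its boundary values, whose $L^2$ norm for harmonic measure at $i$ is at most $\pi$. Outside $[1/2,2]$, the Poisson kernel of a point of $\mathcal R$ is at most $C$ times that of $i$. This proves \eqref{eq:box}. Choose $C_1$ so that \eqref{eq:box} gives $|G|\le R$ on $\mathcal R$.

\smallskip\noindent\emph{Stage 3: reaching $x$.}
Now $X_{h_1}(1)\in[\theta/4,\theta]$. Let $D$ be the closed disc of radius $\rho$ about $g_{h_1}(1)$. Let $\sigma>h_1$ be the first time that the hull grown from time $h_1$, viewed in $g_{h_1}$-coordinates, meets $D$. Require that $\sigma\le h_2$ and that $|\l_t-\l_{h_1}|\le1/10$ on $[h_1,\sigma]$. As $\theta^2<\eta$, Lemma \ref{lem:hit} bounds the probability of $\sigma\le h_2$ below by an absolute constant. The driver leaves the allowed range before $h_2$ with probability $O(L\eta)$. So this stage too is completed with probability at least $c$.

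\smallskip
A failed round ends before $D$ is reached, so it lowers $\Delta$ by a factor of at most $C/\rho$. During the first $n=\lfloor\sqrt m/3\rfloor$ rounds we therefore have $\Delta\ge Re^{-m/2}$. Hence the ray misses $I$ throughout the failed rounds and up to time $\sigma$, and the image of $I$ in Stage 3 lies in $D$. All $n$ rounds fail with probability at most $(1-c)^n$. A success with $k=\infty$ rules out a crossing.

It remains to consider a completed Stage 3. Let $\delta=\rho^{c_0/2}$. At the beginning of each Stage 3, apply Corollary \ref{cor:seal}, after scaling, to the double of $D$ at all multiples of $\delta$ up to time $1$. Outside an event of conditional probability $C\rho^c$, completion of the stage then implies that $D\cap\H$ is swallowed by time $\sigma+\delta$, and that $\l$ moves by at most $1/10$ during $[\sigma,\sigma+2\delta]$.

In that case $\CC(t)$ can meet $B(x,r)$ only for $t\in[\sigma,\sigma+\delta]$. At times near such a $t$, the points of the ray with small $y$ have their $g_{h_1}$-images in $\mathcal R$. So $\CC(t)\subset\overline B(x,R)$, and there is no crossing. The probability of a crossing is thus at most $(1-c)^n+Cn\rho^c$.
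\end{proof}

To choose annuli we use Whitney squares $Q=[x_Q,x_Q+\ell_Q)\times[\ell_Q,2\ell_Q)$, where $\ell_Q\in2^{\mathbb Z}$ and $x_Q\in\ell_Q\mathbb Z$. Given a univalent map $\psi$ and $\e>0$, put
\[
\|Q\|=\diam\psi(Q),\qquad j_Q=\bigl(\e/2\|Q\|\bigr)^{1/2},\qquad A_Q=A(x_Q,\,3\ell_Q,\,2^{j_Q/2}\ell_Q).
\]
By Koebe, $\|Q\|^2$ is comparable to the area of $\psi(Q)$. Number the squares meeting a vertical segment $[a,a+ih]$ as $Q_1,Q_2,\dots$ from the top. Since $\sum j^{-2}<2$,
\begin{equation}\label{eq:select}
\text{any subfamily with }\textstyle\sum\|Q\|\ge\e\text{ contains a square }Q=Q_j\text{ with }j\ge j_Q .
\end{equation}
For this square, $a$ lies in the inner disc of $A_Q$. If $j_Q$ is large, the outer radius of $A_Q$ is less than $h/4$.

\begin{lemma}\label{lem:all}
For every real $x$, the probability that some $\CC(t)$ crosses $A(x,r,R)$ is at most $Cm^{-6}$.
\end{lemma}

\begin{proof}
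If $|x|\ge\sqrt{rR}$, apply Lemma \ref{lem:annulus} to $A(x,r,\sqrt{rR})$. Otherwise a crossing also crosses $A(0,2\sqrt{rR},R/2)$. So we may assume that $x=0$, $r=e^{-m/2}$ and $R=e^{m/2}$.

Let $\psi=\log f_1$. By Proposition \ref{prop:exposed} with $T=t=1$ and $y_0=e^{-m/8}$, outside an event of probability $Ce^{-cm}$ we have
\[
\Re\psi(iy)\ge-m/8-C\ \text{ for all }y>0,\qquad\sup\nolimits_{[0,1]}|\l|\le e^{m/8}.
\]
If $\CC(t)$ now crosses the annulus, then $t>1$, and there are $a,b\in\CC_1(t)$ with $|f_1(a)|<r$ and $|f_1(b)|>R$. We have $0<|a|\le Ce^{m/8}$ and $|b|\ge R/2$. The point $a+i|a|$ is at bounded hyperbolic distance from $i|a|$. So along $[a,a+i|a|]$, the function $\Re\psi$ rises from below $-m/2$ to above $-m/4$.

Apply \eqref{eq:select} with $\e=m/4$ to the squares on which $\Re\psi$ takes a value in $[-m/2,-m/4]$. Since $\|Q\|\le C$, each $j_Q$ is large. Hence $\CC_1(t)$ crosses some such $A_Q$ whose outer radius is at most $|x_Q|$. The family of all squares on which $\Re\psi$ takes such a value is $\F_1$-measurable, and it has $\sum\|Q\|^2\le Cm$. By Lemma \ref{lem:annulus}, the conditional probability is at most
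\[
\sum_QC\exp\bigl(-c(m/\|Q\|)^{1/4}\bigr)\le Cm^{-7}\sum_Q\|Q\|^2\le Cm^{-6}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}: existence]
Fix $\e_0,M>0$, and let $\tau$ be the first time that $\diam\CC(t)\ge\e_0$. By upper semicontinuity the infimum is attained, and $\tau$ is a positive stopping time. We show that the event
\[
\Omega_0=\{\tau\le M,\ \sup\nolimits_{[0,M+1]}|\l|\le M\}
\]
is null. Constants may now depend on $M$ and $\e_0$.

We first claim that almost surely on $\Omega_0$,
\begin{equation}\label{eq:close}
\sup_{z\in\CC(\tau)}\dist(z,\mathbb C\setminus H_s)\to0\qquad\text{as }s\uparrow\tau .
\end{equation}
If not, by compactness there is a disc about some $z_0\in\CC(\tau)$ that lies in every $H_s$ with $s<\tau$. Let $f_{t_n}(iy_n)\to z_0$, with $t_n\to\tau$ and $y_n\to0$. Then $z_0\notin H_\tau$. By Harnack's inequality for $\Im g_s$, the whole disc is swallowed at time $\tau$, so $t_n<\tau$ for large $n$. A rational $z$ near $z_0$ then has $S_{t_n}(z)\ge1/2$ for large $n$. This contradicts Lemma \ref{lem:bubble}.

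Next let $s$ be a stopping time with rational values, and put $\psi=f_s$. Suppose that $\Omega_0$ occurs, that $s<\tau$, and that the supremum in \eqref{eq:close} is at most $\delta$. Choose $a,b\in\CC_s(\tau)$ with $|\psi(a)-\psi(b)|\ge\e_0$, and let $h=|a-b|$. Join $a$ to $b$ by the polygon through $a+ih$ and $b+ih$. Its horizontal side has bounded hyperbolic length. So, after possibly exchanging $a$ and $b$, the squares meeting $[a,a+ih]$ have $\sum\|Q\|\ge\e:=c\e_0$. Take $Q$ from \eqref{eq:select}. It lies in $B(0,C)$, and by \eqref{eq:move} the squares in this disc have $\sum\|Q\|^2\le C$. Fix a small $\delta_1\gg\delta$.

If $\|Q\|\le\delta_1$, then $j_Q$ is large and $\CC_s(\tau)$ crosses $A_Q$. By Lemma \ref{lem:all}, applied given $\F_s$, the probability of this case is at most
\[
C\sum_{\|Q\|\le\delta_1}\|Q\|^3\le C\delta_1 .
\]

Suppose instead that $\|Q\|>\delta_1$. On $B(x_Q,5\ell_Q)\cap\H$, Koebe gives
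\[
\Im w\,|\psi'(w)|\ge c\|Q\|(\Im w/\ell_Q)^2.
\]
On $\CC_s(\tau)$ the left side is at most $2\delta$. So within this disc, $\CC_s(\tau)$ stays below height $\rho\ell_Q$, where $\rho=C(\delta/\delta_1)^{1/2}$. In particular $h\ge\ell_Q/2$. The continuum $\CC_s(\tau)$ therefore crosses $A(x_Q+k\ell_Q/10,\,2\rho\ell_Q,\,\ell_Q/10)$ for some integer $|k|\le20$. There are at most $C\delta_1^{-2}$ such squares. So this case has probability at most $C\delta_1^{-2}(\log1/\rho)^{-6}$.

Every stopping time of a Brownian filtration is predictable \cite[Ch.~V]{RY}. Rounding an announcing sequence up to fine rational grids gives rational-valued stopping times $s_n\to\tau$ with $\P(s_n\ge\tau,\ \tau<\infty)\to0$. By \eqref{eq:close} and the two estimates above,
\[
\P(\Omega_0)\le C\delta_1+C\delta_1^{-2}(\log1/\rho)^{-6}.
\]
Let $\delta\downarrow0$ and then $\delta_1\downarrow0$.
\end{proof}

\subsection{Dimension of the Trace}

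We use the backward martingales of \cite{RS} and a second moment argument in the spirit of \cite{JVL}. For the backward flow from $iy$, let $\Theta_v=y|\partial_w\zeta_v|/\Im\zeta_v\le1$.

\begin{proof}[Proof of Theorem \ref{thm:trace}: dimension]
Now let $L=L_T$ and $d=1+L/8$. If $L=0$ the curve is a segment, so assume $L>0$. By It\^o's formula, the drift of $|\zeta|\Im\zeta\,\Theta^d$ is a nonnegative multiple of $E'-L$. Hence
\begin{equation}\label{eq:super}
\E\bigl[|\zeta_t|\Im\zeta_t\,\Theta_t^d\bigr]\le y^2 .
\end{equation}

\emph{Upper bound.} We may assume $L<8$. Let $D_{n,k}=2^{-n}|f'_{k4^{-n}}(i2^{-n})|$. By \cite{MSY}, almost surely $\max_kD_{n,k}\le2^{-cn}$ for large $n$. Keep only those $k$ with $\Im f_{k4^{-n}}(i2^{-n})\ge\e$. By \eqref{eq:super} and Borel--Cantelli, $\sum_kD_{n,k}^d\le n^2$ for large $n$. So $\sum_kD_{n,k}^{d'}$ decays exponentially for each $d'>d$.

Let $t_n=4^{-n}\lfloor4^nt\rfloor$. By the distortion estimates \cite[Lemmas 3.2 and 3.5]{JVL} and L\'evy's modulus of continuity, for large $n$ and all $t$,
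\[
|f_{t_{n+1}}(i2^{-n-1})-f_{t_n}(i2^{-n})|\le n^CD_{n,\lfloor4^nt\rfloor}.
\]
Cover $\g[0,T]\cap\{\Im z>2\e\}$ by its pieces over the intervals $[k4^{-n},(k+1)4^{-n})$. By Minkowski's inequality, the sum of the $d'$-th powers of their diameters tends to $0$. Since $\e$ is arbitrary and $\dim_H\R=1$, we get $\dim_H\g[0,T]\le d$.

\emph{An estimate at one scale.} Suppose for now that $E_t=Lt$. Let $0<r<\min(1,8/L)$ and
\[
a=r(1+L/4)-Lr^2/8,\qquad b=2r+Lr(1-r)/4 .
\]
Then $b<2$, and $a\to\min(2,d)$ as $r\uparrow\min(1,8/L)$. The process $\Theta^a|\zeta|^r(\Im\zeta)^{b-r}$ is a local martingale started at $y^b$. Weight the law by it, and use the time $ds=dv/|\zeta|^2$. Then $\Im\zeta=ye^{2s}$, and $N=\operatorname{arsinh}(\Re\zeta/\Im\zeta)$ solves
\[
dN=-(4+L/2-Lr)\tanh N\,ds+\sqrt L\,dW .
\]
The drift points toward $0$, so $\sup_{[s,s+1]}|N|$ has bounded second moment. It follows that the time $\int y^2e^{4s}\cosh^2N\,ds$ at which $\Im\zeta=1$, and the value of $|\zeta|$ at that time, are tight as $y\downarrow0$. Undo the weighting, continue the flow to a fixed time, and rescale. We obtain an open rectangle $\mathcal B\Subset\H$ with $\E[\Theta_1^a;\zeta_1\in\mathcal B]\ge cy^b$ for small $y$.

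By \eqref{eq:super} and $b<2$, the values $\Theta_1\notin[y^C,y^c]$ contribute a negligible part. So for each small $y$ there is $\delta\le y^c$ with
\begin{equation}\label{eq:onescale}
\P(\zeta_1\in\mathcal B,\ \delta<\Theta_1<4\delta)>y^2\delta^{-a}=:y^{2\sigma},\qquad\text{where }0<\sigma<1.
\end{equation}

\emph{Lower bound.} Return to the given $E$. For $t\in(0,T)$ let $t_j=t-\sum_{i\ge j}y^{2i}$. Let $A_{t,j}$ be the event in \eqref{eq:onescale} for the map $w\mapsto y^{-j}f_{t_j,t_{j+1}}(y^jw)$. This is an open condition on the driver. By the Lebesgue differentiation theorem and Egorov's theorem, there is a compact $F\subset(0,T)$ of positive measure on which $\P(A_{t,j})\ge y^{2\sigma}$ for all $j\ge j_0$, if $j_0$ is large. Put
\[
\mu_n(dt)=\mathbf 1_F(t)\prod_{j=j_0}^n\frac{\mathbf 1_{A_{t,j}}}{\P(A_{t,j})}\,dt .
\]
For $s<t$, the events $A_{t,j}$ with $t_j\ge s$ are independent of each other and of all the $A_{s,i}$. So the two-point function of $\mu_n$ is at most $1+C(y)|t-s|^{-\sigma}\mathbf 1_{|t-s|\le2y^{2j_0}}$. The limit of this martingale thus has finite energy of each order below $1-\sigma$. It is nonzero with probability tending to $1$ as $j_0\to\infty$. It is carried by the set $F'$ of times at which the closures of all $A_{t,j}$, $j\ge j_0$, occur.

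Let $\mathcal B'$ be the closed hyperbolic unit neighborhood of $\mathcal B$. For $t\in F'$, Koebe shows that $f_{t_j,t_{j+1}}$ maps $y^{j+1}\mathcal B'$ into $y^j\mathcal B'$ with derivative $\asymp\delta/y$. So the sets $f_{t_j}(y^j\mathcal B')$ decrease to a point. This point is $\g(t)$, because $f_{t_j}(iy^j)\to\g(t)$. Its distance from $K_{t_j}$ is at least a random constant times $(c\delta)^j$. Hence, for nearby $s<t$ in $F'$, the distance $|\g(t)-\g(s)|$ is at least a random constant times $(t-s)^{\alpha}$, where $\alpha=\log(c\delta)/\log y^2$. When the limit measure is nonzero, this gives
\[
\dim_H\g[0,T]\ge\frac{1-\sigma}\alpha=\frac{a\log\delta}{\log(c\delta)} .
\]
Let $j_0\to\infty$, then $y\downarrow0$, and then $r\uparrow\min(1,8/L)$.
\end{proof}

\subsection{Criterion for Simple Hulls}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
If $L_T\le4$, then $\l=\int\sqrt{\kappa}\,dW$ with $\kappa\le4$. Such a martingale generates a simple curve by \cite[Theorem 1.2]{MSY}.

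Suppose $L_T>4$. For some $\e>0$, the continuous function $E_t-(4+\e)t$ has a positive increment over some subinterval of $[0,T]$. Its first hitting times of an increasing sequence of intermediate levels give infinitely many non-overlapping intervals of speed greater than $4+\e$. For each of them, Lemma \ref{lem:hit} shows that with probability at least $c(\e)$ the chain restarted at its left endpoint swallows a positive real point within the interval. These events are independent, so almost surely one occurs. But if the hulls formed a simple curve, every restarted hull would meet $\R$ only at $0$.
\end{proof}

\begin{cor}
Let $E$ be the inverse of a strictly increasing subordinator with drift $b\ge0$, independent of $B$, and let $\kappa>0$. Almost surely, $\kappa B_{E_t}$ generates a simple curve if and only if $\kappa^2\le4b$. If $b>0$, it generates a curve of dimension $\min(2,1+\kappa^2/8b)$.
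\end{cor}

\begin{proof}
The subordinator $D$ satisfies $D_t-D_s\ge b(t-s)$, and $D_s/s\to b$ as $s\downarrow0$ \cite[Ch.~III]{Ber}. So the time change $\kappa^2E$ has $L_T=\kappa^2/b$ for every $T$.
\end{proof}

The case $b=0$ is the main theorem of \cite{KLS}, without the assumption of regular variation.

\subsection{An Example without a Trace}

The time change below alternates very fast motion with pauses, on all scales. While a bubble is being closed, the fast motion carries the tip across it infinitely often without filling it.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $1/2<\beta<1$, $0<\e<(1-\beta)/p$ and $a>0$. Take a Poisson process of points $(s,l)\in(0,\infty)\times(0,1)$ with intensity $l^{-1-\beta}\,ds\,dl$, independent of $B$. To each point assign a \emph{sweep}, an interval of length $al^{1+\e}$ on which $\kappa=l^{-\e}$. Follow it by a \emph{pause}, an interval of length $l$ on which $\kappa=0$. Arrange these blocks in the order of $s$. Since $1+\e-\e p>\beta$, almost surely $\kappa\in L^p[0,1]$. By Fubini's theorem it suffices to treat this random $\kappa$.

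\emph{Choice of parameters.} Let $N$ be standard normal, $\xi=1-\sqrt{al}\,N$ and $\xi_*=(\xi^2+4l)^{1/2}$. If sweeps were instantaneous, a block would move a point infinitesimally close to $1$ to modulus $\xi_*$, and would multiply its height by $|\xi|/\xi_*$. Write $\langle\,\cdot\,\rangle=\int_0^\infty\E[\,\cdot\,]\,l^{-1-\beta}dl$, and put
\[
m_1=\langle\log\xi_*\rangle,\qquad m_2=\langle\log(\xi_*/|\xi|)\rangle>0 .
\]
These are continuous in $a$, and $m_1/m_2\to1$ as $a\to0$. As $a\to\infty$, rescaling $l$ gives $a^{-\beta}m_2\to0$ and $a^{-\beta}m_1\to\langle\log|1-\sqrt lN|\rangle$. Since $\E\log|1-\sqrt lN|\sim-l/2$ as $l\to0$, we can fix $\beta$ so near $1$ that this limit is negative. Then fix $\e$, and choose $a$ with $m_1/m_2=-1+\e/4$. Differentiating at $q=0$, we find $q\in(0,1/4)$ with
\begin{equation}\label{eq:neg}
\bigl\langle(|\xi|/\xi_*^2)^q-1\bigr\rangle<0,\qquad\bigl\langle(\xi_*^{2+\e/2}/|\xi|)^q-1\bigr\rangle<0 .
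\end{equation}
Constants now depend on these parameters.

\emph{Effect of one block.} Observe $Z$ between blocks, as a jump Markov process indexed by $s$. Let
\[
V=S^q+(|Z|^{\e/2}/S)^q\ \ge\ |Z|^{q\e/4}.
\]
Suppose $V\le v_0$, a small constant. Then $S$ and $|Z|$ are small, and $S\ge|Z|^{\e/2}$. In terms of $\hat l=l/|Z|^2$, blocks arrive with intensity $|Z|^{-2\beta}\hat l^{-1-\beta}d\hat l$. Let $\sqrt{al}\,N$ be the increment of the driver in a block. Call the block \emph{fatal} if $\hat l>|Z|^{-\e/4}$ or $|X-\sqrt{al}\,N|\le\sqrt S\,|Z|$. Fatal blocks have rate at most
\[
C(|Z|^{\beta\e/4}+\sqrt S)|Z|^{-2\beta}\le CV^2|Z|^{-2\beta}.
\]

In a non-fatal block the sweep has length $\varrho Y^2$, where $\varrho\le a\hat l|Z|^{\e/2}\le a|Z|^{\e/4}$. So it changes $\log Y$ and $\log\U$ by $O(\varrho)$, and it moves $Z$ to $Z'=Z-\sqrt{al}\,N+O(\varrho Y)$. In particular $Y'/|X'|\le C\sqrt S$. The pause then moves $Z'$ to $\sqrt{Z'^2+4l}$. It preserves $XY$, and by \eqref{eq:logs} it lowers $\log\U$ by at most $CS\min(1,l/X'^2)$. Integrating, we find that non-fatal blocks lower $\log\U$ at mean rate at most $CV|Z|^{-2\beta}$, and lower $\log Y$ at mean rate at most $C|Z|^{-2\beta}$.

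Kill the process at the first fatal block, setting $V=0$. As $v_0\to0$, the factors by which a block multiplies $|Z|$ and $S$ converge in law to $\xi_*$ and $|\xi|/\xi_*^2$, with $\hat l$ in place of $l$. For $\hat l\le1$, the mean relative change of each term of $V$ is $O(\hat l)$ by Taylor expansion, since $\E N=0$. For $\hat l>1$ it is $O(\hat l^{q})$. The singularities are of order $|\xi|^{-q}$ and are uniformly integrable. By dominated convergence and \eqref{eq:neg}, the generator applied to $V$ is at most $-cV|Z|^{-2\beta}$ when $v_0$ is small.

\emph{Conclusion.} Let $s^*$ be the first index at which the point is swallowed, a fatal block occurs, or $V>v_0$. Dynkin's formula gives
\[
v_0\,\P(V\text{ exceeds }v_0\text{ at }s^*)+c\,\E\int_0^{s^*}V|Z|^{-2\beta}\,ds\le V_0 .
\]
The integrand is at least $1$. So $\E s^*$, the probability of a fatal block, and the expected loss of $\log\U$ in non-fatal blocks are all at most $CV_0$. Thus, with probability at least $1-CV_0$, the point is swallowed at $s^*$, the quantity $\U$ stays bounded below, and $V\le v_0$ throughout.

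On this event $\log Y\to-\infty$, so $\int_0^{s^*}|Z|^{-2\beta}ds=\infty$. Non-fatal blocks that reverse the sign of $X$ have rate at least $c|Z|^{-2\beta}$, so infinitely many occur. Hence $\arg Z_t$ oscillates between neighborhoods of $0$ and $\pi$ as $t\uparrow T_z$.

This cannot happen if a curve $\g$ generates the hulls up to time $T_z$. Indeed, $\arg Z_t/\pi$ is the harmonic measure at $z$ of the part of $\partial H_t$ to the left of the tip. For $t<t'<T_z$, a Brownian motion that leaves $H_t$ without hitting $\g[t,t']$ leaves $H_{t'}$ at the same point and on the same side. Beurling's estimate then gives
\[
|\arg Z_{t'}-\arg Z_t|\le C(\diam\g[t,t']/\U_t)^{1/2},
\]
so $\arg Z_t$ would converge.

Finally, choose starting points with $|z|\to0$ and $S_0=|z|^{\e/4}$. Then $V_0\to0$, and $s^*\to0$ in probability. So almost surely there is no generating curve on any interval $[0,T]$.
\end{proof}

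\end{document}
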